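\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Gt}{\widetilde G}
\newcommand{\Ht}{\widetilde H}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\glie}{\mathfrak g}
\newcommand{\nlie}{\mathfrak n}
\newcommand{\F}{\mathbf F}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
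\newcommand{\XX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Orbital integrals over local fields of small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a local field $F$ of
characteristic $p>0$, and let $x$ be an $F$-rational element of $G$ or of
its Lie algebra. We show that the centralizer of $x$ in $G(F)$ is always
unimodular. When $p$ is good for $G$, we show that the orbital integrals of
$x$ converge. For arbitrary $p$, we obtain convergence whenever the pair
$(G,x)$ comes from a global function field. The proofs rest on reduction
theory and on a count of the conjugates of $x$ under an arithmetic group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field and $G$ a connected reductive
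$F$-group with Lie algebra $\glie$. Fix $x$ in $G(F)$ or in $\glie(F)$. Two
things are needed for the orbit of $x$ to define an invariant distribution.
The centralizer $G(F)_x$ must be unimodular, so that the orbit carries an
invariant measure, and this measure must be finite on compact subsets of
$G(F)$ or $\glie(F)$. In characteristic $0$ both hold, the second by the
theorem of Deligne and Ranga Rao \cite{RR}.

Suppose from now on that $F$ has characteristic $p>0$. McNinch \cite{Mc}
carried Ranga Rao's argument over to nilpotent elements of standard groups
and to unipotent elements of strongly standard groups. For general elements
of those groups he assumed in addition that $p-1$ exceeds the semisimple
rank, so as to have a rational Jordan decomposition, and he expressed the
hope that this bound is unnecessary. It was known to be unnecessary for inner
forms of $\GL_n$ \cite{DKV}, \cite[\S4.8]{La}. Kim and Park \cite{KP} have
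recently removed it for unitary groups, and they expect their method to reach
the other classical groups when $p\neq2$. Lemaire \cite{Le} constructed
invariant Radon measures on rational unipotent and nilpotent \emph{strata} in
every characteristic. He deduced convergence for an individual orbit when it
is open in its stratum, and also under two hypotheses (H1) and (H2), of which
the first is the unimodularity of the centralizer.

We prove three results, each of them for the group and for the Lie algebra.
First, \emph{$G(F)_x$ is unimodular for every $G$, every $p$ and every $x$}
(Theorem \ref{thm:unimodular}). In particular, Lemaire's hypothesis (H1)
always holds. Second, \emph{if $p$ is good for $G$, then all orbital
integrals converge} (Theorem \ref{thm:good}). There is no condition on the
rank, the center or the isogeny type. Thus the result holds for every
reductive group when $p\ge7$, and for every group without exceptional factors
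when $p\ge3$. Third, \emph{for any $p$, the orbital integrals of $x$ converge
if $(G,x)$ is defined over a subfield of $F$ of transcendence degree at most
$1$} (Theorem \ref{thm:algebraic}). So if $G$ is a reductive group over a
global function field, the orbital integrals of its rational elements
converge at every place. This includes $E_8$ in characteristic $2$, and it
includes inseparable orbits.

One expects convergence with no hypothesis at all, and we do not prove that.
What is left concerns certain inseparable unipotent and nilpotent orbits of
simple groups in bad characteristic; see \S\ref{sub:remaining}.

The third result is the basic one, and its proof is global. Let $\Gamma$ be
an arithmetic lattice and $\gamma$ a rational element. We bound the orbital
integral of $\gamma$ by a sum over a Siegel set, each term of which is,
roughly, the proportion of the lattice points of a box that are
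$\Gamma$-conjugate to $\gamma$. These proportions are bounded, and that gives
unimodularity. For convergence we choose representatives modulo the
centralizer in such a way that, far out in a cusp, the conjugates being
counted lie on a hypersurface. The proportions then decay exponentially. The
estimates are made in \S\ref{sec:counting} and assembled in
\S\ref{sec:global}. In \S\ref{sec:local} we pass to arbitrary local elements
by approximation and descent.

Several ingredients are borrowed. Unfolding over a Siegel set, and the use of
highest weight vectors to recognize a cusp, are standard in work on the trace
formula \cite{Ar}. Parabolic subgroups from which an orbit is induced were
used for truncation by Chaudouard \cite{Ch} in the case of $\GL_n$. The proof
of Lemma \ref{lem:dimension} is modelled on Lusztig's \cite[\S1]{Lu84}. The
descent in \S\ref{sub:descent} is that of Harish-Chandra and Ranga Rao,
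applied to a $p$-power of $x$; that power is also used in \cite[\S8.2]{Mc}.

\section{Generalities on orbits and centralizers}

\subsection{Notation}

All fields have characteristic $p$. For a connected reductive group $G$, the
letter $V$ stands either for $G$ or for $\glie$, and $g\cdot x$ denotes
conjugation or the adjoint action. For a smooth subgroup $L$, we put $V_L=L$
in the first case and $V_L=\Lie(L)$ in the second. To treat both cases at
once, we call nilpotent elements of $\glie$ \emph{unipotent}. The words
unipotent and semisimple are meant over an algebraic closure.

Let $\Gt$ be the simply connected cover of the derived group of $G$. It acts
on $V$, with the same geometric orbits as $G$. Corresponding parabolic or
Levi subgroups of $G$ and $\Gt$ are denoted by the same letter, and $V_P$,
$V_M$ always refer to $G$. For a parabolic subgroup $P=MN$ we write
$\pi:V_P\to V_M$ for the projection. Its fiber through $x$ is $xN$ or
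$x+\nlie$.

\begin{defin}
Let $G$ be defined over the local field $F$, and let $\cA$ be $G(F)$ or
$\Gt(F)$. We say that $x\in V(F)$ is \emph{$\cA$-integrable} if its
stabilizer $\cA_x$ is unimodular and
\[
\int_{\cA/\cA_x}|f(g\cdot x)|\,dg<\infty
\]
for every continuous, compactly supported function $f$ on $V(F)$.
\end{defin}

Since $G(F)$ acts on the pair $(\Gt,V)$ by automorphisms, either notion
depends only on the $G(F)$-orbit of $x$.

\begin{lem}\label{lem:cover}
If $x$ is $\Gt(F)$-integrable, then it is $G(F)$-integrable.
\end{lem}

\begin{proof}
We may replace $G(F)$ and $\Gt(F)$ by their images $\cA$ and $\cA'$ in the
adjoint group. These are closed, and $\cA'$ is normal and cocompact in $\cA$
\cite[3.19--3.20]{BT}. Let $C$ and $C'$ be the stabilizers of $x$.
Integrating over $\cA'/C'$ and then over $\cA/\cA'$, we see that
$g\mapsto f(g\cdot x)$ is integrable on $\cA/C'$ for each $f$.

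Let $U\subset\cA$ be a compact open subgroup. Then $UC/C'$ has finite
measure. It is a disjoint union of orbits $UcC'/C'$ with $c\in C$. The
measure of such an orbit is proportional to the inverse of the volume of
$c^{-1}(U\cap C')c$ in $C'$, hence to a homomorphism $C\to\R_{>0}$. This
homomorphism is bounded, so it is trivial. Therefore there are finitely many
orbits, and $C/C'$ is compact. It follows that $C$ is unimodular, and that
the integrals over $\cA/C$ and $\cA/C'$ are proportional.
\end{proof}

\subsection{The smooth part of a centralizer}

Let $Z$ be an affine group scheme of finite type over a field $E$. It has a
largest smooth closed subgroup $Z^{\sm}$, and $Z^{\sm}(E')=Z(E')$ for every
separable field extension $E'/E$ \cite[Lemma C.4.1]{CGP}. The dimension of
$Z^{\sm}$ may be less than that of $Z$. We detect $Z^{\sm}$ by Weil
restriction.

Suppose that $[E:E^p]=p$, and let $Q$ be a power of $p$. Write $R_Q$ for Weil
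restriction from $E$ to $E^Q$. For an affine $E$-scheme $X$ of finite type we
have $R_QX(E^Q)=X(E)$, and multiplication gives a map
\[
\red:R_QX(\bar E)=X(\bar E\otimes_{E^Q}E)\longrightarrow X(\bar E).
\]
It is surjective when $X$ is smooth.

\begin{lem}\label{lem:greenberg}
If $Q$ is large, then $\red(R_QZ(\bar E))\subset Z^{\sm}(\bar E)$.
\end{lem}

\begin{proof}
Choose $t\in E\smallsetminus E^p$. As $t$ is a $p$-basis, there is a
homomorphism $\iota:E\to\bar E[[\epsilon]]$ which is the identity modulo
$\epsilon$ and satisfies $\iota(t)=t+\epsilon$. It identifies
$\bar E\otimes_{E^Q}E$ with $\bar E[\epsilon]/(\epsilon^Q)$. By Greenberg's
theorem \cite{Gr}, for large $Q$ every point of $Z$ with values in this ring
is congruent modulo $\epsilon$ to a point with values in
$\bar E[[\epsilon]]$. The latter point lies in $Z^{\sm}$. Indeed $t+\epsilon$
is not a $p$-th power, so $\bar E((\epsilon))$ is separable over $\iota(E)$.
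\end{proof}

\subsection{Induced orbits}

In this subsection the ground field is algebraically closed. If a group $L$
acts on a constructible set $S$, put $d_L(S)=\dim S-\dim L$.

\begin{lem}\label{lem:dimension}
Let $P=MN$ be a parabolic subgroup of $G$. Let $O\subset V$ be $G$-stable and
$S\subset V_M$ be $M$-stable, both constructible, and put
$Y=O\cap\pi^{-1}(S)$. Then
\[
2d_P(Y)\le d_G(O)+d_M(S).
\]
\end{lem}

\begin{proof}
We use induction on $\dim G$; the case $P=G$ is clear. Let
$\widetilde Y=G\times^PY$ and $Z=\widetilde Y\times_O\widetilde Y$. Then
$\dim Z\ge2\dim\widetilde Y-\dim O$, that is,
$d_G(Z)\ge2d_P(Y)-d_G(O)$. So it suffices to show $d_G(Z)\le d_M(S)$.

By the Bruhat decomposition, $Z$ is a finite union of pieces
$G\times^{P\cap P'}(Y\cap Y')$. Here a prime denotes conjugation by an
element normalizing a maximal torus of $M$. The groups $P_1=M\cap P'$ and
$P_2=M'\cap P$ are parabolic in $M$ and $M'$, with common Levi factor
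$L=M\cap M'$, and
\[
\dim(P\cap P')=\dim P_1+\dim P_2-\dim L+\dim(N\cap N').
\]
The map $(\pi,\pi')$ sends $Y\cap Y'$ into $Y_1\times_{V_L}Y_2$, where
$Y_1=S\cap V_{P_1}$ and $Y_2=S'\cap V_{P_2}$. Its fibers have dimension at
most $\dim(N\cap N')$. Partition $V_L$ into finitely many $L$-stable
constructible sets $X$ over which the fibers of $Y_1$, and those of $Y_2$,
have constant dimension. The part of $Y\cap Y'$ over $X$ then has
\[
d_{P\cap P'}\le d_{P_1}(Y_1|_X)+d_{P_2}(Y_2|_X)-d_L(X).
\]
By induction, applied to $M$ and $M'$, the right side is at most $d_M(S)$.
\end{proof}

Let $x\in V$ have orbit $O$. We say that $x$ is \emph{induced from} $P$ if
$x\in V_P$ and $O$ meets the fiber of $\pi$ through $x$ in a dense subset
(compare \cite{LS}).

\begin{prop}\label{prop:finite}
An element of $V$ is induced from only finitely many parabolic subgroups.
\end{prop}

\begin{proof}
Fix $P$, and let $S$ be the set of $m\in V_M$ such that $O\cap\pi^{-1}(m)$ is
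dense in $\pi^{-1}(m)$. With $Y$ as in the lemma we have $d_P(Y)=d_M(S)$, so
$d_P(Y)\le d_G(O)$. Hence the equivariant map $G\times^PY\to O$ has finite
fibers. Its fiber over $x$ is the set of conjugates of $P$ from which $x$ is
induced.
\end{proof}

\section{Counting rational points in a cusp}\label{sec:counting}

In this section and the next, $G$ is defined over a global function field
$k$, and $F=k_v$ is a completion. Let $q$ be the order of the residue field
of $F$, let $|\cdot|$ be the normalized absolute value, and let $t\in k$ be a
uniformizer at $v$. The ring $\OO$ of elements of $k$ integral away from $v$
is a cocompact lattice in $F$, and $\OO^\times$ is finite. If $\mathfrak a$
is a fixed fractional ideal of $\OO$, then
\begin{equation}\label{eq:ideal}
\#\{b\in\mathfrak a:|b|\le B\}\asymp B\qquad(B\ge1),
\end{equation}
and the non-zero elements of $\mathfrak a$ are bounded away from $0$.

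\subsection{Reduction theory}

Let $A$ be a maximal $k$-split torus of $\Gt$, of dimension $r$. Choose a
minimal $k$-parabolic subgroup containing $A$, with unipotent radical $N_0$
and simple roots $\Delta$. For $\alpha\in\Delta$ let $P_\alpha$ be the
standard maximal $k$-parabolic subgroup whose unipotent radical involves
$\alpha$. For $J\subset\Delta$ put $P_J=\bigcap_{\alpha\in J}P_\alpha=M_JN_J$.
The letter $\lambda$ will denote a dominant cocharacter of $A$, and
\[
a_\lambda=\lambda(t^{-1}),\qquad
\Pi_J(\lambda)=|\det(a_\lambda\mid\nlie_J)|,\qquad \Pi=\Pi_\Delta .
\]
Thus $|\beta(a_\lambda)|=q^{\pair\beta\lambda}\ge1$ for each positive root
$\beta$.

Fix a compact open subgroup $\prod_{w\neq v}K_w$ of the group of adelic
points of $\Gt$ away from $v$, and let $\Gamma$ be its intersection with
$\Gt(k)$. It is a discrete subgroup of $\Gt(F)$. Let $K\subset\Gt(F)$ be a
compact open subgroup. Reduction theory \cite{Be,Ha,Sp} shows that the adelic
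group of $\Gt$ is the product of $\Gt(k)$, the set of the $a_\lambda$, and a
compact set. Looking at the components away from $v$, we obtain finite sets
$\Xi\subset\Gt(k)$ and $U\subset\Gt(F)$ such that
\begin{equation}\label{eq:reduction}
\Gt(F)=\bigcup_z\Gamma zK,\qquad z=\xi a_\lambda u\quad(\xi\in\Xi,\ u\in U).
\end{equation}
Below, constants implied by $\ll$ and $O(1)$ do not depend on $\lambda$ or on
the varying group elements.

The finite group $\Gamma_z=\Gamma\cap zKz^{-1}$ satisfies
\begin{equation}\label{eq:stabilizer}
\#\Gamma_z\gg\Pi(\lambda).
\end{equation}
Indeed, $\xi^{-1}\Gamma\xi\cap N_0(k)$ is a cocompact lattice in $N_0(F)$.
Its intersection with a compact open subgroup has order at least the volume
of that subgroup divided by the covolume. Apply this to
$a_\lambda(N_0(F)\cap uKu^{-1})a_\lambda^{-1}$.

For $\alpha\in\Delta$, let $e_\alpha$ span the top exterior power of
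$\nlie_\alpha$, and let $W_\alpha\subset\bigwedge\glie$ be the $G$-submodule
it generates. The group $P_\alpha$ acts on $e_\alpha$ by a character
$\chi_\alpha$. On $A$, this is a positive multiple of the fundamental weight
attached to $\alpha$. The stabilizer in $G(k)$ of the line $ke_\alpha$ is
$P_\alpha(k)$. By density of the big cell, this line is the
$\chi_\alpha$-weight space, and every other weight $\chi$ of $W_\alpha$
satisfies
\begin{equation}\label{eq:weights}
\pair\chi\lambda\le\pair{\chi_\alpha}\lambda-\pair\alpha\lambda .
\end{equation}

\subsection{Sparse sets}

The unipotent radical of a $k$-parabolic subgroup is isomorphic to its Lie
algebra as a $k$-variety, equivariantly for a maximal split torus of the
parabolic \cite[\S21]{Bo}. So we may identify $V_{P_J}$ with
$V_{M_J}\times\nlie_J$, compatibly with $A$ and with $\pi$.

\begin{defin}
Let $J\neq\emptyset$. A subset $S\subset V_{P_J}(k)$ is \emph{sparse} if
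there are a power $Q$ of $p$ and an integer $d$ with the following property.
For each $m\in V_{M_J}(k)$, the set $\{n:(m,n)\in S\}$ lies in the zero set
of a non-zero polynomial over $\bar k$, of degree at most $d$, in the
coordinates of the $k^Q$-vector space $\nlie_J(k)$.
\end{defin}

Suppose that $\Sigma\subset R_QV_{P_J}(\bar k)$ is constructible and is dense
in no fiber of the projection to $R_QV_{M_J}$. Then $\Sigma\cap V_{P_J}(k)$
is sparse; the degree is bounded by Noetherian induction on the base. The
case $Q=1$ is allowed.

Call $\DD\subset V(k)$ \emph{bounded away from $v$} if each regular function
on $V$, defined over $k$, maps $\DD$ into a fractional ideal of $\OO$. An
example is $\xi^{-1}\Gamma\cdot\gamma$, for $\gamma\in V(k)$.

\begin{lem}\label{lem:count}
Let $\DD\subset V(k)$ be bounded away from $v$, let $\Omega\subset V(F)$ be
compact, and put $\DD_\lambda=\DD\cap a_\lambda\cdot\Omega$.
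\begin{enumerate}
\item There is a constant $c_0$ such that $\DD_\lambda\subset V_{P_\alpha}$
whenever $\pair\alpha\lambda>c_0$.
\item $\#\DD_\lambda\ll\Pi(\lambda)$.
\item If $S\subset V_{P_J}(k)$ is sparse, there is $\varepsilon>0$ such that
\[
\#(S\cap\DD_\lambda)\ll\Pi(\lambda)\,
q^{-\varepsilon\min_{\alpha\in J}\pair\alpha\lambda}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\delta\in\DD_\lambda$. If $V=G$, consider the coordinates of
$\delta e_\alpha$ of weight $\chi\neq\chi_\alpha$. If $V=\glie$, consider the
coordinates of $\delta$ along the nilradical opposite to $\nlie_\alpha$.
These coordinates lie in a fixed fractional ideal, and they are
$\ll q^{-\pair\alpha\lambda}$; in the first case this follows from
\eqref{eq:weights}. So they vanish when $\pair\alpha\lambda$ is large.

(2) Let $I=\{\alpha:\pair\alpha\lambda>c_0\}$, so that
$\DD_\lambda\subset V_{M_I}\times\nlie_I$. As $\lambda$ varies with $I$
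fixed, the $a_\lambda$ induce only finitely many automorphisms of $V_{M_I}$.
So the first component of $\delta$ is bounded at $v$ as well as away from
$v$, and it lies in a fixed finite set. A coordinate of weight $\beta$ of the
second component lies in a fixed fractional ideal and is
$\ll q^{\pair\beta\lambda}$. Now use \eqref{eq:ideal}.

(3) By (2) we may suppose $J\subset I$. The argument for (2), applied to the
parabolic subgroup $P_I\cap M_J$ of $M_J$, shows that
$\#\pi(\DD_\lambda)\ll\Pi(\lambda)/\Pi_J(\lambda)$. Fix $m$ in this set, and
let $(m,n)\in\DD_\lambda$. Let $n_j$, of weight $\beta_j$, be the coordinates
of $n$ in a basis of weight vectors. Write
\[
n_j=\sum_{i=0}^{Q-1}t^in_{ij}^Q,\qquad n_{ij}\in k .
\]
Since $\OO$ is finite over $\OO^Q$, the $n_{ij}$ lie in a fixed fractional
ideal. The non-zero terms of the sum have distinct valuations, so
$|n_{ij}|\ll q^{\pair{\beta_j}\lambda/Q}$. Hence the $k^Q$-coordinates of $n$
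lie in a product of finite sets $B_{ij}$ with
$\#B_{ij}\asymp q^{\pair{\beta_j}\lambda/Q}$. This product has
$\ll\Pi_J(\lambda)$ elements. By the Schwartz--Zippel lemma \cite{Sc}, a
non-zero polynomial of degree at most $d$ vanishes on a proportion at most
$d/\min\#B_{ij}$ of it. Since
$\pair{\beta_j}\lambda\ge\min_{\alpha\in J}\pair\alpha\lambda$, we may take
$\varepsilon=1/Q$.
\end{proof}

\subsection{Heights}

Let $T\in X_*(A)\otimes\Q$ satisfy $\pair\alpha T=1$ for all
$\alpha\in\Delta$, and put
\[
b_\alpha(\lambda)=\frac{\pair{\chi_\alpha}\lambda}{\pair{\chi_\alpha}T}\ge0,
\qquad s(\lambda)=\max_{\alpha\in\Delta}b_\alpha(\lambda),
\]
with $s(\lambda)=0$ if $\Delta$ is empty. The number of $\lambda$ with
$s(\lambda)\le s$ is $\ll(1+s)^r$.

Choose norms $\|\cdot\|_w$ on $W_\alpha\otimes k_w$ which are $K_w$-invariant
for $w\neq v$, and which for almost all $w$ are the maximum norm in a fixed
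basis of weight vectors. A maximal $k$-parabolic subgroup $P$ is
$\Gt(k)$-conjugate to a unique $P_\alpha$; we call $\alpha$ its \emph{type}.
Let $e_P\in W_\alpha$ be the corresponding translate of $e_\alpha$, and let
$\chi_P$ be the character of $P$ on its line. For $g\in\Gt(F)$ put
\[
b_P(g)=-\frac1{\pair{\chi_\alpha}T}
\log_q\Big(\|g^{-1}e_P\|_v\prod_{w\neq v}\|e_P\|_w\Big).
\]
By the product formula this does not depend on the scaling of $e_P$. We have
$b_P(\eta g)=b_{\eta^{-1}P\eta}(g)$ for $\eta\in\Gamma$, and
\begin{equation}\label{eq:cocycle}
b_P(cg)=b_P(g)+\frac{\log_q|\chi_P(c)|}{\pair{\chi_\alpha}T}
\qquad(c\in P(F)).
\end{equation}

\begin{lem}\label{lem:height}
Let $h=\eta\xi a_\lambda u$ with $\eta\in\Gamma$, $\xi\in\Xi$ and $u\in U$.
Let $P$ have type $\alpha$, and put
$P^*=(\eta\xi)P_\alpha(\eta\xi)^{-1}$.
\begin{enumerate}
\item $b_{P^*}(h)=b_\alpha(\lambda)+O(1)$.
\item For each $c$ there is $c'$ with the following property. If
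$b_P(h)\ge s(\lambda)-c$ and $s(\lambda)>c'$, then $P=P^*$ and
$\pair\alpha\lambda\ge s(\lambda)-c'$.
\end{enumerate}
\end{lem}

\begin{proof}
Up to a bounded error, $b_P(h)$ may be computed from $a_\lambda$ and the
vector $e=(\eta\xi)^{-1}e_P$. This gives (1). If $e$ has a non-zero
coordinate of weight $\chi$, the product formula for that coordinate gives
\[
b_P(h)\le\pair\chi\lambda/\pair{\chi_\alpha}T+O(1).
\]
So the hypothesis of (2) implies $b_\alpha(\lambda)\ge s(\lambda)-O(1)$. By
the definition of $s(\lambda)$, the vector $s(\lambda)T-\lambda$ is a
non-negative combination of simple coroots. We have just seen that the
coefficient of $\alpha^\vee$ is $O(1)$. Pairing with $\alpha$ gives
$s(\lambda)-\pair\alpha\lambda\le O(1)$.

If $P\neq P^*$, we may take $\chi\neq\chi_\alpha$. Then \eqref{eq:weights}
gives $b_P(h)\le s(\lambda)-\pair\alpha\lambda/\pair{\chi_\alpha}T+O(1)$,
which contradicts the hypothesis when $s(\lambda)$ is large.
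\end{proof}

\section{Orbital integrals of global elements}\label{sec:global}

We keep the notation of \S\ref{sec:counting}. This section is devoted to the
following result.

\begin{theorem}\label{thm:global}
Let $G$ be a connected reductive group over a global function field $k$, let
$\gamma\in G(k)$ or $\gamma\in\glie(k)$, and let $F$ be a completion of $k$.
Then $\gamma$ is $\Gt(F)$-integrable and $G(F)$-integrable.
\end{theorem}

By Lemma \ref{lem:cover} it suffices to treat $\Gt(F)$. Let $C$ be the
stabilizer of $\gamma$ in this group, and let $\vol$ be a \emph{left} Haar
measure on $C$. Fix a compact $K$-stable set $\Omega\subset V(F)$ containing
$\gamma$, and put
\[
\XX=\{g\in\Gt(F):g^{-1}\cdot\gamma\in\Omega\},\qquad
w(g)=\vol(C\cap gKg^{-1})^{-1}.
\]
If $C$ is unimodular, the orbital integral of the characteristic function of
$\Omega$ is a constant multiple of $\sum w(g)$, taken over $C\backslash\XX/K$.

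Let $\PP$ be the set of maximal $k$-parabolic subgroups from which $\gamma$
is induced. It is finite by Proposition \ref{prop:finite}. The same
proposition shows that $C^1=C\cap\bigcap_{P\in\PP}P(F)$ has finite index in
$C$; being closed, it is open. Fix a compact open subgroup $C_0\subset C^1$
with $C_0\cap\Gamma=1$. Put
\[
B(g)=\max_{P\in\PP}b_P(g),
\]
with $B=-\infty$ if $\PP$ is empty. By \eqref{eq:cocycle}, for $P\in\PP$ we
have $b_P(h)=b_P(g)+O(1)$ whenever $h\in C_0gK$.

\subsection{Unfolding}

Let $\RR\subset\XX$ consist of elements of distinct double cosets in
$C\backslash\XX/K$. For $z$ as in \eqref{eq:reduction}, put
\[
\DD(z,\RR)=\{\eta^{-1}\cdot\gamma:\eta\in\Gamma,\ \eta z\in C_0\RR K\}.
\]

\begin{lem}\label{lem:unfold}
We have
\[
\sum_{g\in\RR}w(g)\ll\sum_{z=\xi a_\lambda u}\frac{\#\DD(z,\RR)}{\Pi(\lambda)},
\]
with a constant independent of $\RR$.
\end{lem}

\begin{proof}
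Put $\Gamma_\gamma=\Gamma\cap C$. For $g\in\RR$ let $C_g=C\cap gKg^{-1}$, and
choose elements $c_j\in C_0$ representing the double cosets in
$\Gamma_\gamma\backslash C/C_g$ that meet $C_0$. The group $C_0$ injects into
$\Gamma_\gamma\backslash C$. Comparing volumes there, we get
\[
\vol(C_0)\,w(g)\le\sum_j\frac1{\#(\Gamma_\gamma\cap h_jKh_j^{-1})},
\qquad h_j=c_jg .
\]
Write $h_j\in\eta zK$ using \eqref{eq:reduction}, and put
$\delta=\eta^{-1}\cdot\gamma$. Then $\delta$ lies in the $\Gamma_z$-stable
set $\DD(z,\RR)$, and its stabilizer in $\Gamma_z$ is conjugate to
$\Gamma_\gamma\cap h_jKh_j^{-1}$. So the $j$-th term above equals
$\#(\Gamma_z\cdot\delta)/\#\Gamma_z$.

As $g$ and $j$ vary, the double cosets $\Gamma_\gamma h_jK$ are distinct.
Hence those $h_j$ that use the same $z$ give distinct orbits
$\Gamma_z\cdot\delta$. Sum over $g$ and apply \eqref{eq:stabilizer}.
\end{proof}

We have
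$\xi^{-1}\cdot\DD(z,\RR)\subset
(\xi^{-1}\Gamma\cdot\gamma)\cap a_\lambda\cdot(u\cdot\Omega)$, so Lemma
\ref{lem:count} applies to this set. In particular, each term on the right of
Lemma \ref{lem:unfold} is $O(1)$.

For $\alpha\in\Delta$, let $S_\alpha$ be the set of elements of
$V_{P_\alpha}(k)$ that are geometrically conjugate to $\gamma$ and are not
induced from $P_\alpha$. It is sparse, with $Q=1$.

\begin{lem}\label{lem:dichotomy}
Let $z=\xi a_\lambda u$ with $s(\lambda)$ sufficiently large. Suppose that
$\eta\in\Gamma$, $g\in\XX$ and $\eta z\in C_0gK$. Then one of the following
holds.
\begin{enumerate}
\item[(a)] $(\eta\xi)^{-1}\cdot\gamma\in S_\alpha$ for some $\alpha$ with
$\pair\alpha\lambda\ge s(\lambda)-O(1)$.
\item[(b)] $B(g)\ge s(\lambda)-O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\alpha$ with $b_\alpha(\lambda)=s(\lambda)$, and put
$P=(\eta\xi)P_\alpha(\eta\xi)^{-1}$. Lemma \ref{lem:height} gives
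$b_P(\eta z)=s(\lambda)+O(1)$ and $\pair\alpha\lambda\ge s(\lambda)-O(1)$. By
Lemma \ref{lem:count}(1), $\gamma\in V_P$. If $P\notin\PP$ then (a) holds,
and if $P\in\PP$ then (b) holds.
\end{proof}

By Lemma \ref{lem:count}(3), the elements of type (a) contribute
\begin{equation}\label{eq:decay}
\ll\sum_\lambda q^{-\varepsilon s(\lambda)}<\infty
\end{equation}
to the right side of Lemma \ref{lem:unfold}, whatever $\RR$ may be.

\begin{prop}\label{prop:global-unimodular}
The group $C$ is unimodular.
\end{prop}

\begin{proof}
Take $\RR=\{g\}$. Elements of type (b) occur only for
$s(\lambda)\le B(g)+O(1)$, so
\[
w(g)\ll\big(1+\max(B(g),0)\big)^r .
\]
Let $c\in C^1$ and $g=c^n$, with $n$ an integer. By \eqref{eq:cocycle} the
right side is $O((1+|n|)^r)$. The left side is $w(1)\mu(c)^{n}$, where $\mu$
is the modular character of $C$ or its inverse. Hence $\mu$ is trivial on
$C^1$, and therefore on $C$.
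\end{proof}

\subsection{The choice of representatives}

By \eqref{eq:cocycle}, the group $C^1$ acts on the vector
$(b_P(g))_{P\in\PP}$ by translations. These form a lattice in a rational
subspace $\mathcal L\subset\R^\PP$. Consider the rational polytope
\[
\mathcal N=\Big\{(n_P)\in\R_{\ge0}^\PP:\ \sum n_P=1,\ (n_P)\perp\mathcal L\Big\}.
\]
The duality theorem of linear programming states that
\[
\inf_{(l_P)\in\mathcal L}\ \max_P\,(b_P(g)+l_P)
=\max_{(n_P)\in\mathcal N}\sum_Pn_Pb_P(g),
\]
both sides being $-\infty$ if $\mathcal N$ is empty. If $\mathcal N$ is not
empty, the maximum is attained at one of its finitely many vertices. We can
then move $g$ by $C^1$ so that $\sum_Pn_P(B(g)-b_P(g))=O(1)$ for that vertex,
and every term of this sum is non-negative.

Consequently every $C^1$-orbit in $\XX$ contains an element $g$ which is
\emph{reduced} in the following sense: either $B(g)\le0$, or there is a
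vertex $n$ of $\mathcal N$ such that
\begin{equation}\label{eq:reduced}
b_P(g)\ge B(g)-O(1)\quad\text{for all $P$ with $n_P>0$}.
\end{equation}
The constant does not depend on the orbit.

\begin{lem}\label{lem:sparse}
Let $n$ be a vertex of $\mathcal N$, let $J$ be the set of types of the $P$
with $n_P>0$, and let $\xi\in\Xi$. Let $\Gamma(n,\xi)$ be the set of
$\eta\in\Gamma$ such that $(\eta\xi)^{-1}P(\eta\xi)$ is standard whenever
$n_P>0$. Then
\[
S_{n,\xi}=\{(\eta\xi)^{-1}\cdot\gamma:\eta\in\Gamma(n,\xi)\}
\]
is a sparse subset of $V_{P_J}(k)$.
\end{lem}

\begin{proof}
We may suppose that there is some $\eta_0\in\Gamma(n,\xi)$. The $P$ with
$n_P>0$ then have distinct types. Put $\delta=(\eta_0\xi)^{-1}\cdot\gamma$;
it is induced from $P_\alpha$ for each $\alpha\in J$. Every element of
$S_{n,\xi}$ has the form $y\cdot\delta$, where
$y=(\eta\xi)^{-1}\eta_0\xi$ lies in $P_J(k)\cap\xi^{-1}\Gamma\xi$.

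Let $\chi=\prod_{\alpha\in J}\chi_\alpha^{m_\alpha}$, where the $m_\alpha$
are positive integers, divisible by $\#\OO^\times$ and proportional to
$n_P/\pair{\chi_\alpha}T$ for the $P$ of type $\alpha$. The characters
$\chi_\alpha$ map $P_J(k)\cap\xi^{-1}\Gamma\xi$ into $\OO^\times$. So
$\chi(y)=1$ for all the elements $y$ above. Since $n\perp\mathcal L$, we also
have $|\chi|=1$ on a subgroup of finite index in $\Gt(F)_\delta$.

Let $Z$ be the scheme-theoretic stabilizer of $\delta$ in $\Gt$, and let
$H=Z^{\sm}$. By Proposition \ref{prop:finite}, the identity component $H^0$
lies in $P_J$. We claim that $\chi$ is trivial on $H^0$. Otherwise it is
non-trivial on a maximal $k$-torus of $H^0$. Being defined over $k$, it is
then non-trivial on a split subtorus, so $|\chi|$ is unbounded on $H^0(F)$.
This is a contradiction. Thus $\chi$ takes finitely many values on
$(H\cap P_J)(\bar k)$.

Choose $Q$ as in Lemma \ref{lem:greenberg} for $Z$, and put
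\[
\Sigma=\{y\cdot\delta:\ y\in R_QP_J(\bar k),\ \chi(\red y)=1\}.
\]
This is a constructible subset of $R_QV_{P_J}(\bar k)$ containing
$S_{n,\xi}$. It suffices to show that $\Sigma$ is dense in no fiber over
$R_QV_{M_J}$.

Suppose that it is dense in some fiber. Choose a cocharacter $\nu$ of $A$,
central in $M_J$, with $\pair\chi\nu\neq0$. For $\tau\in\bar k^\times$,
regard $\nu(\tau)$ as a point of $R_QP_J(\bar k)$. It preserves each fiber,
so $\nu(\tau)\cdot\Sigma$ meets $\Sigma$. We obtain an element
$y_2^{-1}\nu(\tau)y_1$ of $R_QZ(\bar k)$, with $y_i\in R_QP_J(\bar k)$ and
$\chi(\red y_i)=1$. Its image under $\red$ lies in $(H\cap P_J)(\bar k)$, and
$\chi$ takes the value $\tau^{\pair\chi\nu}$ there. Since $\tau$ is
arbitrary, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $\RR$ be a set of reduced representatives for $C\backslash\XX/K$. In view
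of Proposition \ref{prop:global-unimodular}, it remains to show that the
right side of Lemma \ref{lem:unfold} is finite. The terms with $s(\lambda)$
bounded are finite in number, and the elements of type (a) are accounted for
by \eqref{eq:decay}.

So let $s(\lambda)$ be large, and suppose that $\eta z\in C_0gK$ with
$g\in\RR$ and $B(g)\ge s(\lambda)-O(1)$. Then $B(g)>0$, and
\eqref{eq:reduced} holds for some vertex $n$. Hence
$b_P(\eta z)\ge s(\lambda)-O(1)$ whenever $n_P>0$. Lemma \ref{lem:height}(2)
now shows that $\eta\in\Gamma(n,\xi)$, and that
$\pair\alpha\lambda\ge s(\lambda)-O(1)$ for all $\alpha\in J$. Thus
$(\eta\xi)^{-1}\cdot\gamma$ lies in one of the finitely many sparse sets
$S_{n,\xi}$. By Lemma \ref{lem:count}(3), the number of such elements is
$\ll\Pi(\lambda)q^{-\varepsilon s(\lambda)}$. Their total contribution is
therefore finite, as in \eqref{eq:decay}.
\end{proof}

\section{Orbital integrals of local elements}\label{sec:local}

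From now on $G$ is a connected reductive group over a local field $F$.

\subsection{Approximation}

By an \emph{algebraic subfield} of $F$ we mean the algebraic closure $\kappa$
in $F$ of a dense global subfield. The extension $F/\kappa$ is regular, and
$\kappa$ is a union of global fields with completion $F$.

Every subfield of transcendence degree at most $1$ over $\F_p$ lies in an
algebraic subfield. To see this, let $b\in F$ be transcendental over $\F_p$.
After extracting $p$-th roots we may suppose $b\notin F^p$. Then $F$ is
finite and separable over the closure of $\F_p(b)$. By Krasner's lemma, some
finite extension of $\F_p(b)$ is dense in $F$.

\begin{lem}\label{lem:approx}
Let $\kappa$ be an algebraic subfield of $F$.
\begin{enumerate}
\item Let $X$ be a $\kappa$-scheme of finite type, and let
$\Sigma\subset X_{\bar\kappa}$ be constructible. Every point of $X(F)$ lying
in $\Sigma$ is a limit of points of $X(\kappa)$ lying in $\Sigma$.
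\item The group $G$ has a model over $\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Replace $X$ by the Zariski closure of the given point. Since $F/\kappa$
is regular, $X$ is geometrically integral, and the point is smooth and
geometrically generic. So $\Sigma$ contains all nearby points of $X(F)$.
Choose \'etale coordinates over $\kappa$. A nearby point whose coordinates
lie in $\kappa$ is algebraic over $\kappa$, hence is $\kappa$-rational, and
such points exist by the implicit function theorem.

(2) Spread $G$ out to a reductive group scheme $\mathcal G$ over
$X=\operatorname{Spec}D$, where $D\subset F$ is a finitely generated
$\kappa$-algebra. The scheme of isomorphisms from $G$ to $\mathcal G$ is
smooth over $X_F$, and it has an $F$-point above the tautological point of
$X(F)$. So it has $F$-points above all nearby points. Now use (1).
\end{proof}

Call $x\in V(F)$ \emph{algebraic} if the pair $(G,x)$ is obtained by
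extension of scalars from a subfield of transcendence degree at most $1$ over
$\F_p$. Such a pair comes from a dense global subfield. So Theorem
\ref{thm:global} gives:

\begin{theorem}\label{thm:algebraic}
In any characteristic, every algebraic element of $G(F)$ or $\glie(F)$ is
$\Gt(F)$-integrable and $G(F)$-integrable. \qed
\end{theorem}

\begin{cor}\label{cor:smooth}
Fix a model of $G$ over an algebraic subfield $\kappa$. Suppose that the
stabilizer of $x\in V(F)$ in $G$ is smooth, and that the geometric orbit of
$x$ contains a point of $V(\bar\kappa)$. Then $x$ is $\Gt(F)$-integrable.
\end{cor}

\begin{proof}
The orbit map is smooth, so $G(F)\cdot x$ is open in the set of $F$-points of
the geometric orbit. By Lemma \ref{lem:approx}(1) it contains a point of
$V(\kappa)$.
\end{proof}

\subsection{Unimodularity}

\begin{theorem}\label{thm:unimodular}
Let $G$ be any connected reductive group over $F$, and let $x\in G(F)$ or
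$x\in\glie(F)$. Then $G(F)_x$ is unimodular.
\end{theorem}

\begin{proof}
For $y\in V(F)$, let $H_y$ be the smooth part of the stabilizer of $y$ in
$G$. Then $G(F)_y=H_y(F)$, and its modular character is, up to inversion,
$c\mapsto|\det(\Ad c\mid\Lie H_y)|$. We will approximate $x$ by algebraic
elements without changing $\dim H_x$.

Fix a model of $G$ over an algebraic subfield $\kappa$, and choose $Q$ as in
Lemma \ref{lem:greenberg} for the stabilizer of $x$. Since
$\kappa\otimes_{\kappa^Q}F^Q=F$, the Weil restrictions $R_QG$ and $R_QV$ are
defined over $\kappa^Q$. For $y\in R_QV(\bar F)$, let $e(y)$ be the dimension
of the image under $\red$ of the stabilizer of $y$ in $R_QG(\bar F)$. This is
a constructible function, defined over $\bar\kappa$. We have
$e(y)\ge\dim H_y$ for all $y\in V(F)$, and $e(x)=\dim H_x$ by the choice of
$Q$.

Let $c\in H_x(F)$. Spread out $(x,H_x,c)$ over an affine $\kappa$-variety
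$X$. We obtain a morphism $\sigma\mapsto x_\sigma$ from $X$ to $V$, a smooth
subgroup scheme $\mathcal H\subset G_X$ of relative dimension $\dim H_x$
fixing it, and a section $\sigma\mapsto c_\sigma$ of $\mathcal H$. The
original triple is the fiber at some $\sigma_0\in X(F)$.

Apply Lemma \ref{lem:approx}(1) to $R_QX$ and the fields
$\kappa^Q\subset F^Q$. It gives points $\sigma\in X(\kappa)$, arbitrarily
close to $\sigma_0$, with $e(x_\sigma)=\dim H_x$. For these points
$\mathcal H_\sigma$ is open in $H_{x_\sigma}$. Since $x_\sigma$ is algebraic,
Theorem \ref{thm:algebraic} gives
$|\det(\Ad c_\sigma\mid\Lie\mathcal H_\sigma)|=1$. By continuity the same
holds at $\sigma_0$.
\end{proof}

\subsection{Descent to unipotent elements}\label{sub:descent}

Let $x\in V(F)$. Its Jordan decomposition need not be defined over $F$.
However, for a large power $Q$ of $p$, the element $z=x^Q$ (respectively
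$z=x^{[Q]}$) is rational and semisimple. It has the same centralizer as the
semisimple part $x_s$ of $x$, because the two have the same eigenspaces in a
faithful representation. The orbit of $z$ is closed and separable, the
connected centralizer $H=Z_G(z)^0$ is a reductive $F$-group of maximal rank,
and $x\in V_H(F)$ \cite[9.1, 9.2, 11.12, 13.19]{Bo}.

Since $H$ fixes $x_s$, the image $\bar x$ of $x$ in $H_{\ad}$ (respectively
$\Lie H_{\ad}$) is unipotent. Write
\[
H_{\ad}=\prod_iR_{F_i/F}H_i,\qquad \bar x=(x_i),
\]
where each $H_i$ is absolutely simple and adjoint over a finite separable
extension $F_i$ of $F$.

\begin{prop}\label{prop:descent}
If each $x_i$ is $\Ht_i(F_i)$-integrable, then $x$ is $G(F)$-integrable.
\end{prop}

\begin{proof}
The hypothesis says that $\bar x$ is $\Ht(F)$-integrable. If $h\in\Ht(F)$
fixes $\bar x$, then $h\cdot x$ differs from $x$ by a central semisimple
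element. That element is trivial, because $x$ and $h\cdot x$ have the same
semisimple part. So $x$ and $\bar x$ have the same stabilizer. Moreover
$h\cdot\bar x$ is bounded whenever $h\cdot x$ is. Hence $x$ is
$\Ht(F)$-integrable, and it is $H(F)$-integrable by Lemma \ref{lem:cover}.

The group $H(F)_x$ has finite index in $G(F)_x$, so it suffices to integrate
over $G(F)/H(F)_x$. Let $\Omega\subset V(F)$ be compact. If
$g\cdot x\in\Omega$, then $g\cdot z$ lies in a fixed compact set. The orbit
map $G(F)/H(F)\to V(F)$ of $z$ is proper, since the orbit is closed and
separable. So $g\in U_1H(F)$ for a fixed compact set $U_1$. Integrate first
over $H(F)/H(F)_x$. The inner integral is bounded by the orbital integral for
$H$ of the characteristic function of $(U_1^{-1}\cdot\Omega)\cap V_H(F)$, and
the outer one is over a compact subset of $G(F)/H(F)$.
\end{proof}

\subsection{Good characteristic}

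Recall that the bad primes for a simple group are as follows. There are none
in type $A$; they are $2$ in types $B$, $C$, $D$; they are $2,3$ in types
$G_2$, $F_4$, $E_6$, $E_7$; and they are $2,3,5$ in type $E_8$. A prime is
good for $G$ if it is bad for none of its simple factors.

\begin{prop}\label{prop:simple}
Let $H$ be an absolutely simple adjoint $F$-group, and let $x\in V_H(F)$ be
unipotent. Suppose that the stabilizer of $x$ is smooth, or that $H$ has type
$A$. Then $x$ is $\Ht(F)$-integrable.
\end{prop}

\begin{proof}
Choose a model of $H$ over an algebraic subfield $\kappa$. There are finitely
many geometric unipotent orbits \cite{Lu76,HS}, so each contains a
$\bar\kappa$-point. The first case now follows from Corollary
\ref{cor:smooth}.

Let $H$ be a form of $\PGL_n$, and let $G'$ be the corresponding form of
$\GL_n$. We claim that there is $y\in\Lie(G')(F)$ with three properties: it
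has a single eigenvalue; it has the same stabilizer as $x$ in $\Ht(F)$; and
$h\cdot y$ is bounded whenever $h\cdot x$ is bounded.

In the Lie algebra case, let $y$ be any rational preimage of $x$. Its
semisimple part is a scalar $a$, and the stabilizers agree as in the proof of
Proposition \ref{prop:descent}. If $h\cdot x$ is bounded, then $h\cdot y-c$
is bounded for some scalar $c$ depending on $h$. Its eigenvalue $a-c$ is then
bounded, and so is $h\cdot y$.

In the group case, lift $x$ to $\tilde x\in\GL_n(F_1)$ over a finite
separable splitting field $F_1$. Then $\tilde x$ has a single eigenvalue. Let
$F_s$ be a separable closure of $F$. The algebra $F_s[\tilde x]$, viewed as a
subspace of $\Lie(G')(F_s)$, depends only on $x$. Its formation is compatible
with inner automorphisms and with inverse transpose, so it is Galois stable.
Its generators form a non-empty Zariski open subset, so it has an
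$F$-rational generator $y$. The elements $y$, $\tilde x$ and $x$ have the
same stabilizer. If $h\cdot x$ is bounded, then so is $h\cdot\tilde x$, whose
determinant is fixed; and $y$ is a polynomial in $\tilde x$. This proves the
claim.

It now suffices to show that $y$ is $\Ht(F)$-integrable. Let $a$ be its
eigenvalue. For a suitable power $Q$ of $p$, the element $a^Q$ lies in $F_s$,
and its Galois conjugates are among $\pm a^Q$. So $a^{2Q}\in F$. We now
\emph{choose} the algebraic subfield $\kappa$ to contain $a^{2Q}$, and take a
model of $G'$ over it. The Jordan form of $y$ is a $\bar\kappa$-point of its
geometric orbit, and stabilizers in $\GL_n$ are smooth. Corollary
\ref{cor:smooth} applies.
\end{proof}

\begin{theorem}\label{thm:good}
Let $G$ be a connected reductive group over a local field $F$ whose
characteristic is good for $G$. Then every element of $G(F)$ and of
$\glie(F)$ is $G(F)$-integrable.
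\end{theorem}

\begin{proof}
Use the notation of \S\ref{sub:descent}. The characteristic is good for the
maximal rank subgroup $H$ \cite[\S2]{Mc}, hence for each $H_i$. If $H_i$ is
not of type $A$, the characteristic is then very good for $H_i$, and all
stabilizers in $H_i$ are smooth \cite[I.5]{SS}, \cite[\S2]{Mc}. Apply
Propositions \ref{prop:simple} and \ref{prop:descent}.
\end{proof}

\subsection{What remains in bad characteristic}\label{sub:remaining}

The same proof, together with Theorem \ref{thm:algebraic}, gives the
following in every characteristic.

\begin{cor}
Let $x\in V(F)$, and let $(H_i,x_i)$ be as in \S\ref{sub:descent}. Suppose
that, for each $i$ such that $p$ is bad for $H_i$, the element $x_i$ is
algebraic or has a smooth stabilizer. Then $x$ is $G(F)$-integrable. \qed
\end{cor}

So convergence in general is reduced to the case of a unipotent element of an
absolutely simple adjoint group in bad characteristic which is not algebraic
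and whose stabilizer is not smooth. The orbit of such an element carries an
invariant measure, by Theorem \ref{thm:unimodular}. By Lemma
\ref{lem:approx}, the element is a limit of integrable elements of its own
geometric orbit. But the constants in \S\ref{sec:global} depend on the global
element $\gamma$, and we have not been able to make them locally uniform.
That case is left open.

\end{document}
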